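# A Weyl law for real opers and polynomial bounds for unitary opers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex simple adjoint group $G$ and every compact Riemann surface of genus $g\ge2$, we prove that the number of $G$-opers with real monodromy and size at most $t$ is asymptotic to $c\,t^{(2g-2)\dim G}$, where $c>0$ is an explicit volume in the Hitchin base. Away from the discriminant, these opers correspond bijectively to Bohr–Sommerfeld lattice points. We also prove the discreteness conjecture of Etingof–Frenkel–Kazhdan for every $G$, allowing regular singularities. Finally, we bound the number of unitary opers polynomially in the local exponents. In rank one this bounds the number of classes of spherical conical metrics.

## 1. Results

### 1.1. Setting

Let $G$ be a complex simple group of adjoint type, with maximal torus $T$ and Weyl group $W$. A bar denotes conjugation with respect to the split real form $G(\mathbb R)$, in which $T$ is split. Let $(e,h,f)$ be the standard principal triple in $\mathfrak g$. Choose a real basis $e_1,\dots,e_r$ of the centralizer of $e$ with $[h,e_i]=2(d_i-1)e_i$. By Kostant's theorem, $\mathbb C[\mathfrak g]^G$ has generators of degrees $d_i$ whose values at $f+\sum q_ie_i$ are the $q_i$.

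Let $X$ be a compact Riemann surface of genus $g$ with canonical bundle $K$. Let $D$ be a set of $n$ points, with $2g-2+n>0$, and put $\Gamma=\pi_1(X\setminus D)$. Set
$$\hat{\mathcal B}=\bigoplus_i H^0(K^{d_i}(d_iD))\ \supset\ \mathcal B=\bigoplus_i H^0(K^{d_i}((d_i-1)D)),$$
$$d=\dim\mathcal B=(g-1)\dim G+\tfrac n2(\dim G-r).$$

Fix a projective structure on $X$. By [BD], the $G$-opers with regular singularities on $D$ are the connections given in projective charts by
$$Y'=\Phi_qY,\qquad \Phi_q=f+\sum q_i(z)e_i,\qquad q\in\hat{\mathcal B}.$$
Let $\rho_q:\Gamma\to G$ be the monodromy. Prescribing the local exponents means choosing a coset $\mathrm{Op}_\mu=\mu+\mathcal B$, where $\mu$ lies in a fixed graded complement of $\mathcal B$. Write
$$t\cdot q=(t^{d_i}q_i),\qquad \langle q\rangle=\max_i\|q_i\|^{1/d_i}.$$

The *character* of a representation is its image in $\mathrm{Hom}(\Gamma,G)/\!/G$. An oper is *real* if $\rho_q$ is conjugate to $\bar\rho_q$. It is *unitary* if it has the character of a representation into a compact subgroup.

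### 1.2. Previous work

For $G=PGL_2$, Tan [Ta] proved Eremenko's conjecture that $\mathrm{Op}_\mu$ contains finitely many unitary opers. His proof gives no estimate in terms of $\mu$. Eremenko's next question is how many there are [Er, Question 1]. Counts are known in special cases [Er, CZ].

Real opers form the conjectural spectrum of the analytic Langlands correspondence [Te, EFK]. Etingof, Frenkel and Kazhdan conjectured that they are discrete [EFK, Conjecture 1.11(1)] and that their monodromy is conjugate into $G(\mathbb R)$ [EFK, §1.3].

- For $PGL_2$, discreteness is due to Faltings [Fa]. Grafting describes the real opers and their asymptotics [Go, SW, Du].
- For general $G$, Wakabayashi [Wa] proved that the real opers induced from $PGL_2$ are isolated.
- For $SL_n$ and $D=\emptyset$, Dimakis and Wentworth [DW] proved transversality, hence discreteness. They report a forthcoming proof of discreteness by Etingof, Frenkel and Kazhdan, which I have not seen.

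These higher-rank results do not construct real opers. Gaiotto and Witten [GW, §5] gave a physical argument that large real opers should be governed by a lattice of periods. I know of no earlier rigorous count in higher rank.

### 1.3. New results

Suppose first that $D=\emptyset$. For $a\in\mathcal B$, the cameral curve $\Sigma_a\subset K\otimes\mathfrak t$ consists of the $\mathfrak t$-valued covectors conjugate to the semisimple part of $\Phi_a\,dz$. It is a branched $W$-cover of $X$ and carries a tautological $\mathfrak t$-valued form $\lambda_a$. Let $\mathcal B^{\rm reg}$ be the dense Zariski open set on which the discriminant $\prod_\alpha\alpha(\lambda_a)$, a product over all roots, has simple zeros on $X$.

For a $W$-module $A$, let $\underline A$ be the sheaf on $X$ of locally constant equivariant $A$-valued functions on $\Sigma_a$. Let $\Lambda\subset\mathfrak t_{\mathbb R}$ be the coweight lattice. For $a\in\mathcal B^{\rm reg}$ put
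$$\mathbf L=H^1(X,\underline\Lambda)\ \subset\ \mathbf H=H^1(\Sigma_a,\mathfrak t_{\mathbb R})^W,\qquad \Pi(a)=\tfrac1\pi[\operatorname{Im}\lambda_a]\in\mathbf H .$$
The pair $(\mathbf H,\mathbf L)$ is locally constant in $a$, and $\Pi$ is a local diffeomorphism (Lemma 5.1). Let $\mathrm{vol}$ be the pullback under $\Pi$ of the Haar measure for which $\mathbf L$ has covolume one. Extend it by zero to $\mathcal B$.

**Theorem A (Weyl law).** *Let $D=\emptyset$, and let $\Omega\subset\mathcal B$ be a bounded set with Lebesgue-null boundary. Then $\mathrm{vol}(\Omega)<\infty$, and as $t\to\infty$,*
$$\#\{q\in t\cdot\Omega: q\text{ is real}\}=(\mathrm{vol}(\Omega)+o(1))\,t^{(2g-2)\dim G}.$$
*The same formula holds if one counts only opers with monodromy conjugate into $G(\mathbb R)$. Real opers are Zariski dense in the space of opers.*

In particular, the conjecture on the split form holds for a set of real opers of density one.

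**Theorem B (Bohr–Sommerfeld rule).** *Let $D=\emptyset$. Every $a_0\in\mathcal B^{\rm reg}$ has a neighbourhood $\mathcal U$ with maps $\Theta_t:\mathcal U\to\mathbf H$ satisfying $\Theta_t=t\Pi+O(1)$ in $C^1$, with the following property. For each compact $\mathcal K\subset\mathcal U$ there is $c>0$ such that, for large $t$:*

1. *If $a\in\mathcal K$ and $t\cdot a$ is real, then $\Theta_t(a)$ lies within $e^{-ct}$ of a point of $\mathbf L$. Distinct such $a$ give distinct lattice points.*
2. *If $a\in\mathcal K$ and $\Theta_t(a)\in\mathbf L$, then there is $a'$ within $e^{-ct}$ of $a$ such that $\rho_{t\cdot a'}$ is conjugate into $G(\mathbb R)$.*

Now let $D$ be arbitrary.

**Theorem C.** *There is $C=C(G,X,D)$ such that, for all $\mu,\nu$:*

1. *For $R\ge1$, there are at most $CR^{2d}$ pairs $(q,q')\in\mathrm{Op}_\mu\times\mathrm{Op}_\nu$ with $\langle q\rangle,\langle q'\rangle\le R$ such that $\rho_q$ and $\bar\rho_{q'}$ have the same character. In particular, the real opers form a closed discrete subset of $\mathrm{Op}_\mu$.*
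2. *The space $\mathrm{Op}_\mu$ contains at most $C(1+\langle\mu\rangle)^{2d}$ unitary opers.*

Projective equivalence classes of conformal spherical metrics with cone angles $2\pi\beta_i$ on $D$ inject into the unitary $PGL_2$-opers with leading coefficients $(\beta_i^2-1)/4$ [Er, §4]. This gives:

**Corollary D.** *The number of such classes is at most $C(X,D)\,(1+\max_i\beta_i)^{6g-6+2n}$.*

The constants are not effective, and I do not claim that the exponent in Corollary D is sharp. I also do not prove that real opers yield $L^2$ eigenfunctions.

**Sources of ideas.** The totally real subspace in §4 comes from [Ta]. Lemma 2.1 is a form of Sibuya's block diagonalization. The norms in §3 are an elementary version of the harmonic maps to buildings in [KNPS]; Robinson fields are used in rank one in [CT]. The three subdominant solutions in §6 are classical, and they underlie abelianization in [GMN].

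## 2. Local splitting

After the constant gauge transformation $t^{-h/2}$, the oper $t\cdot a$ becomes
$$Y'=t\Phi_aY. \tag{2.1}$$
Call this flat bundle $E_a$, suppressing $t$. For a Möbius change of chart $\phi$, its transition function is $\exp(-\frac{\phi''}{2t\phi'}e)(\phi')^{h/2}$. So the underlying bundle is independent of $a$ and depends smoothly on $1/t\in[0,1]$. At $1/t=0$ the form $\Phi_a\,dz$ is globally defined. We use Hermitian metrics that are smooth in $1/t\in[0,1]$.

**Lemma 2.1.** *Fix $a_0\in\hat{\mathcal B}$ and $z_0\notin D$. Let $s\in\mathfrak t$ be conjugate to the semisimple part of $\Phi_{a_0}(z_0)$, and let $\mathfrak l$ be its centralizer. On a fixed neighbourhood of $(a_0,z_0)$ one can write $\Phi_a=\mathrm{Ad}(P_a)B_a$ with $B_a\in\mathfrak l$. For large $t$, a substitution $Y=P_ae^\xi\tilde Y$ with $\xi=O(1/t)$ turns (2.1) into*
$$\tilde Y'=(tB_a+O(1))\tilde Y,$$
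*with coefficient in $\mathfrak l$. All these functions are holomorphic in $(a,z)$.*

*Proof.* After a constant conjugation, $A_0=\Phi_{a_0}(z_0)$ has semisimple part $s$. Put $\mathfrak m=[s,\mathfrak g]$. The operator $M=\mathrm{ad}A_0|_{\mathfrak m}$ is invertible. Hence $(\eta,B)\mapsto\mathrm{Ad}(e^\eta)B$ is a local biholomorphism $\mathfrak m\times\mathfrak l\to\mathfrak g$ at $(0,A_0)$. This gives $P_a$ and $B_a$.

In the gauge $P_a$ the coefficient is $tA$, where $A=B_a+O(1/t)$. A further gauge $e^\xi$ with $\xi\in\mathfrak m$ gives the coefficient $t\,\mathrm{Ad}(e^{-\xi})A-e^{-\xi}(e^\xi)'$. Its $\mathfrak m$-component vanishes exactly when
$$\xi'=t\,(M\xi+N(\xi,A)).$$
Here $N$ is holomorphic, $N(0,A)=A_{\mathfrak m}=O(1/t)$, and $\partial_\xi N(0,A_0)=0$.

Choose a small $\vartheta\in\mathbb C$ such that $\vartheta M$ has no imaginary eigenvalue. Let $\pi_\pm$ be its spectral projections for the right and left half-planes. On a thin rhombus with acute vertices $z_0\pm\vartheta$, consider
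$$\xi(z)=t\sum_\pm\int_{z_0\pm\vartheta}^z e^{t(z-w)M}\pi_\pm N(\xi(w),A(w))\,dw.$$
Along straight segments the kernels are $O(e^{-ct|z-w|})$. So the right side is a contraction on a small ball of bounded holomorphic functions of $(a,z)$, uniformly in large $t$. Its fixed point satisfies $\xi=O(1/t)$ and $\xi'=O(1)$. ∎

**Corollary 2.2.** *Let $t=t_j\to\infty$ and $a_j\to a$. Outside a finite subset of $X$, the bundle $E_{a_j}$ has local fundamental solutions $He^{tS}$ with $|H^{\pm1}|\le e^{o(t)}$. Here $S$ is holomorphic, $\mathfrak t$-valued and independent of $j$, and $S'$ is conjugate to the semisimple part of $\Phi_a$.*

*Proof.* Remove $D$ and the finitely many points where the eigenvalue $0$ of $\mathrm{ad}\,\Phi_a$ has more than its minimal multiplicity. Near any other point, $\mathrm{ad}B_a$ is nilpotent on $\mathfrak l$. Thus $B_a=S'+(\text{nilpotent})$ with $S$ central in $\mathfrak l$. Factoring out $e^{tS}$ leaves the coefficient $t(\text{nilpotent}+o(1))$. For any $\epsilon>0$, a continuous nilpotent matrix locally has norm less than $\epsilon$ in a suitable basis. Gronwall's inequality, with finitely many changes of basis, gives $|H^{\pm1}|\le C_\epsilon e^{C\epsilon t}$. ∎

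## 3. Exponential separation of characters

Let $\mathcal D$ be a slight open enlargement of a fundamental polygon in the universal cover of $X\setminus D$, with radial sides near the punctures. The set $\mathcal S=\{\gamma:\gamma\mathcal D\cap\mathcal D\ne\emptyset\}$ is finite and generates $\Gamma$. Let $F$ be a finite list of generators of $\mathbb C[G^{\mathcal S}]^G$. Two representations have the same character exactly when $F$ takes the same value on them.

**Proposition 3.1.** *For each $R$ there is $M$ with the following property. Let $t_j\to\infty$, and let $a_j\to a$ and $b_j\to b$ in $\hat{\mathcal B}$, where $a,b\in\mathcal B$ and $\langle a\rangle,\langle b\rangle\le R$.*

1. *If $|F(\rho_{t_j\cdot a_j})-F(\bar\rho_{t_j\cdot b_j})|\le e^{-Mt_j}$ for all $j$, then $a=b$.*
2. *If all the opers $t_j\cdot a_j$ are unitary, then $a=0$.*

Fix a nonprincipal ultrafilter. For complex sequences with $|x_j|\le e^{O(t_j)}$, put $|x|=\lim|x_j|^{1/t_j}$ along it. Modulo those with $|x|=0$, these sequences form a non-archimedean valued field $\mathbb K$ of characteristic zero, a Robinson field.

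Let $E$ be a finite-dimensional $\mathbb K$-representation of $\Gamma$. A *harmonic norm* on $E$ is an equivariant family of norms $\|\cdot\|_z$, indexed by the points of the universal cover not lying over a finite set $D'\supset D$, which locally has the form
$$\Big\|\sum c_iv_i\Big\|_z=\max_i|c_i|e^{h_i(z)}.$$
Here $(v_i)$ is a basis and the $h_i$ are harmonic. We also require $|dh_i|=O(|z|^{\kappa-1})$ for some $\kappa>0$, in a coordinate centred at each point of $D'$.

**Lemma 3.2.** *The multiset $\{dh_i\}$ depends only on the semisimplification of $E$.*

*Proof.* Consider a multivalued function $u$ on $X\setminus D'$ whose branches differ by constants. Suppose it is locally a maximum of finitely many harmonic functions with the above gradient bound. Then $\Delta u$ is a globally defined positive measure. For a cutoff $\chi_\epsilon$ at distance $\epsilon$ from $D'$,
$$\int\chi_\epsilon\Delta u=-\int\nabla\chi_\epsilon\cdot\nabla u=O(\epsilon^\kappa).$$
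Hence $u$ is harmonic. If $u$ is single-valued, it is bounded and therefore constant. Write $h_I=\sum_{i\in I}h_i$.

*Two norms on one representation.* Let $C$ be the change of basis between their local bases. The logarithm of the norm of the identity on $\bigwedge^kE$, from the first norm to the second, is
$$u_k=\max_{|I|=|J|=k}\big(\log|\det C_{IJ}|+h'_I-h_J\big).$$
It is single-valued, hence constant.

At a given point, perform Gaussian elimination on $C$, always pivoting on an entry for which $|C_{ij}|e^{h_i'-h_j}$ is largest. By the ultrametric inequality, this produces nested sets $I_1\subset I_2\subset\cdots$ and $J_1\subset J_2\subset\cdots$ that attain all the maxima $u_k$ at that point. Each harmonic function $h'_{I_k}-h_{J_k}$ then has a local maximum, so it is constant. Successive differences give $\{dh_i'\}=\{dh_i\}$.

*Subrepresentations.* Let $E'\subset E$ be invariant, with Plücker coordinates $\omega_I$. The function $\log\|\omega\|_z=\max_I(\log|\omega_I|+h_I)$ is harmonic by the first paragraph. By the maximum principle, an index set $I$ attaining the maximum at one point attains it nearby.

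The space $E'$ has a basis $v_i'=v_i+\sum_{j\notin I}c_{ij}v_j$ for $i\in I$. Up to sign, the $c_{ij}$ are Plücker coordinates divided by $\omega_I$. So $|c_{ij}|e^{h_j}\le e^{h_i}$ near the point, and replacing $v_i$ by $v_i'$ preserves the formula for the norm. Thus $E'$ and $E/E'$ inherit harmonic norms whose multisets partition $\{dh_i\}$. Induction and the previous step finish the proof. ∎

*Proof of Proposition 3.1.* Fix a representation $V$ of $G$. Let $Y_j$ solve (2.1) for $(t_j,a_j)$ and equal $1$ at a base point of $\mathcal D$. Write $Y_j(\gamma z)=Y_j(z)\rho_j(\gamma)^{-1}$. By Gronwall's inequality, the $\rho_j$ define a representation $\rho$ on $V\otimes\mathbb K$. Put
$$\|v\|_z=\lim|Y_j(z)v_j|^{1/t_j}.$$
This is continuous in $z$. By Corollary 2.2 it has the required local form, and the $2\partial h_i$ are the eigenvalues of $\Phi_a\,dz$ on $V$. Since $a\in\mathcal B$, these are $O(|z|^{\kappa-1})$ at $D$, with $\kappa=1/\max d_i$. So we have a harmonic norm. Integrating the gradient bound gives
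$$e^{-C}|v|\le\|v\|_z\le e^C|v|\qquad(z\in\mathcal D),$$
where $C=C(R,V)$.

Suppose a representation $\tilde\rho$ satisfies $|\tilde\rho(\gamma)-\rho(\gamma)|<e^{-2C}$ for $\gamma\in\mathcal S$. The ultrametric inequality gives $\|\tilde\rho(\gamma)v\|_{\gamma z}=\|v\|_z$ whenever $z,\gamma z\in\mathcal D$. Hence the norms on $\mathcal D$ extend to a harmonic norm for $\tilde\rho$ with the same $dh_i$. All of this applies equally to the conjugated solutions for $b_j$.

We now use the Hörmander–Łojasiewicz inequality [Hö]: a polynomial map $p$ with nonempty zero set $Z$ satisfies $\operatorname{dist}(x,Z)^k\le C(1+|x|)^l|p(x)|$ for some $C,k,l$. Apply it to the variety of pairs of homomorphisms $\Gamma\to G$ with equal $F$.

Under hypothesis (1), our pairs have size at most $e^{C(R)t_j}$. So they lie within $e^{-M't_j}$ of pairs with equal characters, where $M'\to\infty$ as $M\to\infty$. The perturbed representations on $V\otimes\mathbb K$ have equal traces, hence isomorphic semisimplifications. For large $M$, Lemma 3.2 shows that $\Phi_a$ and $\Phi_b$ have the same eigenvalues on $V$. Traces of powers in finitely many $V$ generate $\mathbb C[\mathfrak g]^G$. Choosing $M$ large enough for all of these gives $a=b$.

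Under hypothesis (2), $\rho$ has the traces of a representation defined by a sequence of unitary ones. The latter preserves a constant norm. By Lemma 3.2 all $dh_i$ vanish, so $a=0$. ∎

## 4. Counting near a totally real subspace

Normalize $dd^c$ so that $(dd^c\log|z|)^N=\delta_0$ on $\mathbb C^N$. We use two standard facts [De, Chapter III].

- **Mass at a zero.** Near an isolated zero of a holomorphic map $\mathsf f$, the measures $(dd^c\max(\log|\mathsf f|,-k))^N$ converge as $k\to\infty$. The limit has mass at least $1$ at that zero.
- **Chern–Levine–Nirenberg inequalities.** Let $w,u$ be plurisubharmonic on a ball $B$, with $|w|\le M$. On a smaller ball, $\int(1+|u|)(dd^cw)^N\le CM^N(1+\|u\|_{L^1(B)})$.

**Lemma 4.1.** *Write $z=x+iy\in\mathbb C^N$, and let $0<\epsilon\le1$. Let $\mathsf f$ be a holomorphic map on $\{|z|<10\}$. Suppose $v=t^{-1}\log|\mathsf f|$ satisfies $v\le M$ everywhere and $v\ge-M$ where $|y|\ge\epsilon$. Put $w=\max(v,-M)$. Then a subset $A$ of the closed unit ball contains at most*
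$$C_N\,t^N\int_{\operatorname{dist}(z,A)<5\epsilon}(dd^cw)^N$$
*zeros of $\mathsf f$.*

*Proof.* All zeros lie in $\{|y|<\epsilon\}$. Suppose a positive-dimensional component of the zero set meets the unit ball. The strictly plurisubharmonic function $3|y|^2-|z|^2$ is at least $-1$ somewhere on it, and less than $-90$ on it near $|z|=10$. It therefore attains a maximum on the component, which is impossible. So the zeros in $A$ are isolated.

Fix a smooth convex function $\psi\ge0$ that vanishes on $(-\infty,0]$ and is at least $1$ on $[3,\infty)$. Fix a cutoff $\chi\ge0$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $x^0\in\mathbb R^N$ with $|x^0|\le1$, set
$$\phi(z)=\psi\Big(4-\epsilon^{-2}\operatorname{Re}\sum(z_k-x^0_k)^2\Big)\,\chi(|y|/\epsilon).$$
This function is supported in $B(x^0,4\epsilon)$ and is plurisubharmonic on $\{|y|<\epsilon\}$. It is at least $1$ where $|x-x^0|\le\epsilon$ and $|y|\le\epsilon$.

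For $k\ge M$, put $v_k=\max(v,-k)$ and $T_k=\sum_{l=0}^{N-1}(dd^cv_k)^l\wedge(dd^cw)^{N-1-l}$. The difference $v_k-w$ is nonpositive and vanishes where $|y|\ge\epsilon$. Hence
$$\int\phi\,\big[(dd^cv_k)^N-(dd^cw)^N\big]=\int(v_k-w)\,dd^c\phi\wedge T_k\le0.$$
Let $k\to\infty$. The number of zeros in $A$ with $|x-x^0|\le\epsilon$ is then at most $t^N\int\phi\,(dd^cw)^N$.

Finally, sum over a maximal $\epsilon$-separated set of real parts $x^0$ of zeros in $A$. The balls $B(x^0,4\epsilon)$ have bounded overlap. ∎

*Proof of Theorem C.* We may assume $N=2d>0$. In linear coordinates, the map $(a,b)\mapsto(a+\bar b,\ i(a-\bar b))$ identifies $\mathcal B\times\bar{\mathcal B}$ with $\mathbb C^N$, and the diagonal with $\mathbb R^N$. Rescale so that the unit ball contains $\{\langle a\rangle,\langle b\rangle\le1\}$. Put
$$\mathsf f_t(a,b)=F(\rho_{\mu+t\cdot a})-F(\bar\rho_{\nu+t\cdot b}).$$
There is a constant $M$, *independent of $\epsilon$*, such that $\mathsf f_t$ satisfies the hypotheses of Lemma 4.1 whenever
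$$t\ge C_\epsilon(1+\langle\mu\rangle+\langle\nu\rangle).$$
Indeed, the upper bound is Gronwall's inequality. If the lower bound failed for every $C_\epsilon$, a convergent subsequence of counterexamples would contradict Proposition 3.1(1).

For a pair as in (1), the elements $\mu,\nu,q-\mu,q'-\nu$ all have size $O(R)$. Take $\epsilon=1$, and let $t$ be a large fixed multiple of $R$. Lemma 4.1 and the Chern–Levine–Nirenberg inequalities prove (1).

Every unitary $q\in\mathrm{Op}_\mu$ satisfies $\langle q\rangle\le C(1+\langle\mu\rangle)$. Otherwise, take a sequence of counterexamples $q_j$ and put $t_j=\langle q_j\rangle$. A subsequence of $t_j^{-1}\cdot q_j$ tends to a nonzero element of $\mathcal B$, contradicting Proposition 3.1(2).

Up to an inner automorphism, the compact conjugation of $G$ is the split conjugation composed with the diagram automorphism $-w_0$. This automorphism fixes $e,h,f$ and multiplies invariants of degree $d_i$ by $(-1)^{d_i}$. It therefore sends $\Phi_q$ to $\Phi_{(-1)\cdot q}$. So for unitary $q$, the representations $\rho_q$ and $\bar\rho_{(-1)\cdot q}$ have the same character. Now apply (1) with $\nu=(-1)\cdot\mu$. ∎

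**Proposition 4.2.** *Let $D=\emptyset$, and let $p\ne0$ be a polynomial on $\mathcal B$. For small $\delta>0$,*
$$\limsup_{t\to\infty}\ t^{-2d}\,\#\{a:\langle a\rangle\le1,\ |p(a)|\le\delta,\ t\cdot a\text{ is real}\}\le C_p/|\log\delta|.$$

*Proof.* Apply Lemma 4.1 to $\mathsf f_t$ and the corresponding subset $A$ of the diagonal. Take $\epsilon$ so small that $|p|\le2\delta$ within distance $5\epsilon$ of $A$. Then use the Chern–Levine–Nirenberg inequality with $u=\log|p|$. The resulting constant does not depend on $\delta$, because $M$ does not depend on $\epsilon$. ∎

## 5. Periods

From now on $D=\emptyset$. For $a\in\mathcal B^{\rm reg}$, the curve $\Sigma_a$ is smooth. At each ramification point exactly one pair of roots $\pm\alpha$ vanishes, and $\alpha(\lambda_a)^2$ has a simple zero on $X$. The local monodromy is the reflection $s_\alpha$, and the stalk of $\underline{\mathfrak t}$ there is $\ker\alpha$. Let $Q\subset\Lambda$ be the coroot lattice.

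**Lemma 5.1.**

1. *The curve $\Sigma_a$ is connected. Hence its monodromy group is $W$, and $\chi(\lambda_a)$ vanishes on no open set when $0\ne\chi\in\mathfrak t^*$.*
2. *The map $(\dot a,\dot b)\mapsto\partial_{\dot a}[\lambda_a]-\overline{\partial_{\dot b}[\lambda_a]}$ is an isomorphism $\mathcal B\times\bar{\mathcal B}\to\mathbf H\otimes\mathbb C$. Hence $\Pi$ is a local diffeomorphism.*
3. *We have $H^0(X,\underline{\mathfrak t}_{\mathbb R}/\underline\Lambda)=0$. Hence $\mathbf L$ is a lattice in $\mathbf H$.*
4. *The map $H^2(X,\underline Q)\to H^2(X,\underline\Lambda)$ is zero.*

*Proof.* (1) The direct image of $\mathcal O_{\Sigma_a}$ is a sum of bundles $K^{-k}$, where $k$ runs through the degrees of a homogeneous basis of the coinvariant algebra of $W$. Degree zero occurs once, so $h^0(\mathcal O_{\Sigma_a})=1$. If $\chi(\lambda_a)$ vanished identically, so would all its $W$-translates. This would force $\lambda_a=0$.

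(2) The groups $H^0$ and $H^2$ of $\underline{\mathfrak t}$ vanish, and there are $(2g-2)(\dim G-r)$ branch points. The Euler characteristic gives $\dim\mathbf H=2d$.

The class $\partial_{\dot a}[\lambda_a]$ is represented by the derivative $\dot\lambda$ at fixed $z$. Near a branch point, write $\alpha(\lambda)^2=u\,dz^2$. Then $\alpha(\dot\lambda)=\dot u\,dz/(2\sqrt u)$ is holomorphic on $\Sigma_a$, and so is the component of $\dot\lambda$ in $\ker\alpha$. The form $\dot\lambda$ determines $\dot a$. Now use the Hodge decomposition and count dimensions.

(3) A global section is a $W$-invariant element of $T$ killed by the root of every ramification point. Every $W$-orbit of roots occurs at some ramification point, since the product of $\alpha(\lambda_a)$ over the orbit is a section of a positive power of $K$. So all roots kill the element. As $G$ is adjoint, it is trivial.

(4) By Poincaré duality on the complement of the branch points, this is the map of coinvariants $Q_W\to\Lambda_W$. Every coroot has the form $x-s_\alpha x$ with $x\in\Lambda$, so the map is zero. ∎

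## 6. Local real structures

Fix $a_0\in\mathcal B^{\rm reg}$. Let $a$ vary in a small ball $\mathcal U$ around it, which we shrink finitely many times. A theta characteristic lifts $E_a$ to the simply connected cover $\tilde G$, with maximal torus $\tilde T$. Solutions in this section take values in $\tilde G$. We write $\approx$ for equality up to $O(e^{-ct})$ for some $c>0$.

We repeatedly use a consequence of the strict maximum principle.

$(\star)$ *Let $u$ be a nonconstant harmonic function on a domain, and let $C_t$ be constants. If $|C_te^{tu}|\le e^{o(t)}$ on the domain, then $C_te^{tu}\approx0$ on compact subsets. This holds uniformly for compact families of such $u$.*

On a simply connected set away from the branch points, choose a sheet of $\Sigma_a$ and a primitive $S$ of $\lambda_a$. A *WKB frame with phase $S$* is a fundamental solution
$$Y=He^\sigma,\qquad H=P\,(1+O(1/t)),\qquad\sigma=tS+O(1)\in\mathfrak t,$$
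with all factors holomorphic in $(a,z)$. Here $P$ is independent of $t$, and $\mathrm{Ad}(P)\lambda_a=\Phi_a\,dz$. Such frames exist locally by Lemma 2.1 with $\mathfrak l=\mathfrak t$. One changes the sheet by multiplying $Y$ on the right by a real representative of an element of $W$.

**Lemma 6.1.** *Let $Y,Y^\dagger$ be WKB frames on the same sheet, with phases $S,S^\dagger$. On compact subsets,*
$$Y^\dagger=(1+O(e^{-ct}))\,Ye^\kappa,\qquad\kappa=t(S^\dagger-S)+O(1)\in\mathfrak t,$$
*where $\kappa$ is constant in $z$ and holomorphic in $a$.*

*Proof.* Since $P^{-1}P^\dagger\in\tilde T$, we may absorb it into $\sigma^\dagger$ and assume $P=P^\dagger$. Write $Y^\dagger=YC$. Then $e^\sigma Ce^{-\sigma^\dagger}=1+O(1/t)$. So $C$ has a Gauss decomposition $u_-e^\kappa u_+$, in which
$$e^\sigma u_-e^{-\sigma},\qquad e^{\sigma+\kappa-\sigma^\dagger},\qquad e^{\sigma^\dagger}u_+e^{-\sigma^\dagger}$$
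are all $1+O(1/t)$. Apply $(\star)$ to the root coordinates of the logarithms of the two outer factors. Both factors are $\approx1$. ∎

For a local section $x$ of $\underline{\mathfrak t}$, put
$$\iota(x)=\mathrm{Ad}(Y)x=\mathrm{Ad}(H)x,\qquad\mathbf e(x)=\exp(2\pi i\,\iota(x)).$$
These are flat, and $|\iota(x)|$ is comparable to $|x|$. By Lemma 6.1, a change of WKB frame changes $\iota(x)$ by $O(e^{-ct}|x|)$.

**Lemma 6.2.** *Let $z_0$ be a branch point of $a_0$. Let $S$ be a $W$-equivariant primitive of $\lambda_a$ over a neighbourhood of $z_0$, holomorphic in $a$. There are a disc $U\ni z_0$, a cover of $U\setminus\{z_0\}$ by three sectors, and a fundamental solution $Y$ on $U$, holomorphic in $a$, with the following property. On any compact subset of a sector, for $a$ close enough to $a_0$, the product of $Y$ with a constant element of $\tilde G(\mathbb R)$ is a WKB frame with phase $S$.*

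*Proof.* Apply Lemma 2.1, where now $\mathfrak l=\ker\alpha\oplus\mathfrak{sl}_2$. The central part integrates to $\exp(tS^0+O(1))$, where $S^0$ is the $\ker\alpha$-component of $S$. What remains is a traceless rank-two system $y'=(tB+O(1))y$. The eigenvalues of $B$ are $\pm\zeta'$, where $\zeta=\alpha(S)/2$ is defined up to sign.

For $a=a_0$, choose a coordinate $\tau$ with $\zeta=\pm\tau^{3/2}$. Put $U=\{|\tau|<\epsilon\}$ and $p_k=\epsilon e^{2\pi ik/3}$ for $k\in\mathbb Z/3$. Let $V_k$ be $U$ slit along the radius opposite to $p_k$. Let $\zeta_k$ be the branch on $V_k$ that is positive at $p_k$.

The map $\zeta_k$ identifies $V_k$ with $\{0<|\zeta|<\epsilon^{3/2},\ |\arg\zeta|<3\pi/2\}$. Each point is reached from $p_k$ by at most two $\zeta$-segments along which $\operatorname{Re}\zeta_k$ has strictly negative derivative. This property persists for $a$ near $a_0$, locally uniformly in the endpoint.

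Let $v_k$ be a holomorphic eigenvector of $B$ for $-\zeta_k'$. Let $y_k$ be the solution equal to $e^{-t\zeta_k}v_k$ at $p_k$. In an eigenbasis, let $m$ be the ratio of the other component of $y_k$ to its $v_k$-component. Along one of our paths,
$$\frac{dm}{ds}=2t\frac{d\zeta_k}{ds}\,m+O\big((1+|m|)^2\big),\qquad m(0)=0.$$
Thus $m=O(1/t)$. Integrating the equation for the $v_k$-component gives
$$y_k=e^{-t\zeta_k+O(1)}\,(v_k+O(1/t)).$$

Our sectors are the larger components of the sets $V_k\cap V_{k+1}$. On such a sector $\zeta_{k+1}=-\zeta_k$. So the Wronskians $\Delta_k=\det(y_{k+1},y_{k+2})$ are $e^{O(1)}$. Replace $y_k$ by $\Delta_ky_k/\sqrt{\Delta_0\Delta_1\Delta_2}$. The asymptotic formula is unchanged, and now
$$y_0+y_1+y_2=0,\qquad\det(y_k,y_{k+1})=1.$$
The three matrices $(y_k,y_{k+1})$ therefore differ by right factors in $SL_2(\mathbb Z)$, and each has WKB form on its sector. To obtain $Y$, map $(y_0,y_1)$ to $\tilde G$ by the real root homomorphism of $\alpha$. Then restore the central factor and the gauge of Lemma 2.1. ∎

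The constants in this proof centralize $\ker\alpha$. So for $x\in\underline{\mathfrak t}(U)$, the sections $\iota(x)$ and $\mathbf e(x)$ are defined and flat on all of $U$.

### The cover

Take a small round disc about each branch point of $a_0$, compactly contained in the disc of Lemma 6.2. Call the closed concentric disc of half the radius its *core*. Cover the rest of $X$ by finitely many much smaller round discs that miss the cores and carry WKB frames near their closures. Arrange that each small disc meeting a branch disc lies compactly in one sector.

Denote all these discs by $U_i$. Let $U_i^\circ$ be $U_i$ with its core, if any, removed. We have solutions $Y_i$ on $U_i$ with phases $S_i$. All intersections are convex, so the Čech complex $C^\bullet(\underline A)$ computes $H^\bullet(X,\underline A)$. It is independent of $a\in\mathcal U$. Our sign conventions are that $(\delta x)_{ij}=x_i-x_j$ and that $(S_i-S_j)$ represents $[\lambda_a]$.

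### The map $\Theta_t$

Put
$$J_i=Y_i\bar Y_i^{-1}.$$
This is a flat isomorphism $\bar E_a\to E_a$ over $U_i$. It is unchanged when $Y_i$ is multiplied on the right by a real constant. On $U_i^\circ$ it therefore has the local form $He^{\sigma-\bar\sigma}\bar H^{-1}$, and is bounded there.

On overlaps, after such real multiplications, Lemma 6.1 gives
$$Y_i=(1+O(e^{-ct}))\,Y_je^{\kappa_{ij}},\qquad\kappa_{ij}=t(S_i-S_j)+O(1).\tag{6.1}$$
With $\theta=\frac1\pi\operatorname{Im}\kappa\in C^1(\underline{\mathfrak t}_{\mathbb R})$, this implies
$$J_i\approx\mathbf e(\theta_{ij})J_j.\tag{6.2}$$

This relation holds in $\tilde G$, so $\delta\theta\approx\ell$ for a cocycle $\ell\in C^2(\underline Q)$. The cocycle $\ell$ is bounded in $t$ by (6.1), and independent of $a$ by continuity. By Lemma 5.1(4), it is the coboundary of a bounded element of $C^1(\underline\Lambda)$. Subtract that element from $\theta$. Now $\delta\theta\approx0$, and (6.2) still holds in $G$. From here on, isomorphisms are isomorphisms of $G$-bundles.

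Fix a linear map $\mathrm{pr}:C^1(\underline{\mathfrak t}_{\mathbb R})\to\mathbf H$ that sends cocycles to their classes. Define
$$\Theta_t(a)=\mathrm{pr}\,\theta.$$
By (6.1) and Cauchy's estimates in $a$, we have $\Theta_t=t\Pi+O(1)$ in $C^1$.

## 7. Proof of Theorem B

We work along sequences $t\to\infty$ and $a\to a_\infty\in\mathcal U$, passing to subsequences freely. A quantity is *moderate* if it is at most $e^{o(t)}$, and *negligible* if it is $\approx0$. Isomorphisms of $G$-bundles are measured as maps of adjoint bundles. In particular, an isomorphism and its inverse have comparable norms.

Flat moderate sections have moderate derivatives of every order. By interpolation, a negligible section with moderate derivatives has negligible derivatives.

**Lemma 7.1.** *Let $s$ be a section of $\mathrm{ad}E_a$ or of $\mathrm{Hom}(\mathrm{ad}\bar E_a,\mathrm{ad}E_a)$, with $\nabla s\approx0$.*

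1. *If $s$ is moderate, or negligible, on the boundary of a disc, then the same holds inside.*
2. *If $s\ne0$ is flat on all of $X$, then $\max|s|/\min|s|$ is moderate.*
3. *If $s$ is a moderate section of $\mathrm{ad}E_a$ on $U_i^\circ$, then $s\approx\iota(x)$ on compact subsets, for some $x\in\underline{\mathfrak t}(U_i)$.*

*Proof.* Suppose $|\nabla s|\le e^{-2ct}$. By Gronwall's inequality, on every sufficiently small disc $s$ is within $e^{-ct}$ of a flat section.

The functions $t^{-1}\log(|s|+2e^{-ct})$ are uniformly Lipschitz. By Corollary 2.2, outside a finite set they are locally within $o(1)$ of a maximum of finitely many harmonic functions. After subtracting constants, any limit is therefore continuous and subharmonic outside a finite set. It is thus subharmonic everywhere. The maximum principle gives (1). The same argument for $t^{-1}\log|s|$ on $X$ gives (2).

For (3), write a nearby flat section in a WKB frame. Its root components are negligible by $(\star)$. So locally $s\approx\iota(x)$ with $x$ constant. These constants agree on overlaps up to negligible errors. Going around a core gives $x\approx s_\alpha x$, so we may take $x\in\ker\alpha$. ∎

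An *approximate real structure* is a smooth isomorphism $J:\bar E_a\to E_a$ such that
$$J\approx\mathbf e(-x_i)J_i\quad\text{on each }U_i,\text{ with all derivatives},\tag{7.1}$$
for some bounded $x\in C^0(\underline{\mathfrak t}_{\mathbb R})$. By Lemma 7.1(1), $J$ and its derivatives are moderate. Also $\nabla J\approx0$ and $\bar J^{-1}\approx J$.

By (6.2), the right sides of (7.1) agree on overlaps up to negligible errors exactly when
$$\theta\approx\delta x\pmod{C^1(\underline\Lambda)}.\tag{7.2}$$
In that case they can be patched: average them with a partition of unity and project to the nearest point of $G$. This is legitimate because they are bounded on overlaps. Since $\delta\theta\approx0$, we conclude:

*An approximate real structure exists if and only if $\operatorname{dist}(\Theta_t(a),\mathbf L)\approx0$.*

### Necessity

**Proposition 7.2.** *Every flat isomorphism $I:\bar E_a\to E_a$ is an approximate real structure.*

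*Proof.* Away from the branch points of $a_\infty$, take a WKB frame $He^\sigma$. Then
$$H^{-1}I\bar H=e^\sigma Ce^{-\bar\sigma},\qquad C\in G\text{ constant}.$$
Split this operator on $\mathfrak g$ into blocks according to the weights of $T$. The $(\chi,\chi')$-block has norm $\mathrm{const}\cdot e^{\operatorname{Re}(\chi-\chi')(\sigma)}$. So the diagonal blocks have constant norm. The other blocks are negligible relative to $\min|I|$, by Lemma 7.1(2), Lemma 5.1(1) and $(\star)$. Fix a non-branch point $z_1$. It follows that $|I|/|I(z_1)|$ is locally bounded off the branch points.

Suppose $|I(z_1)|\to\infty$, and take the pointwise limit of $I/|I(z_1)|$ along an ultrafilter. Since $I$ preserves invariant polynomials, the image of this limit consists of nilpotent elements. The limit is block diagonal, so in the frame $P$ its image is $T$-stable. The image is therefore a sum of root spaces.

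The set of roots that occur is nonempty and locally constant. Hence it is stable under the monodromy group $W$, and it contains a pair $\pm\alpha$. But $\mathfrak g_\alpha+\mathfrak g_{-\alpha}$ contains nonzero semisimple elements. This is a contradiction.

Thus $e^\sigma Ce^{-\bar\sigma}$ is a bounded element of $G$ with negligible off-diagonal blocks. These blocks vanish exactly on $T$, and their differential is injective normal to $T$. So the element is negligibly close to $T$. Hence, locally on $U_i^\circ$,
$$IJ_i^{-1}\approx\mathbf e(-x)$$
with $x\in\mathfrak t$ constant and bounded.

On a branch disc, lift $IJ_i^{-1}$ to $\tilde G$ over the whole disc. On the annulus $U_i^\circ$, the lift is locally $\approx Y\tilde cY^{-1}$ with $\tilde c\in\tilde T$. Going around the core gives
$$\tilde c\approx s_\alpha(\tilde c)=\tilde c\cdot\check\alpha(\alpha(\tilde c))^{-1}.$$
In $\tilde G$ the coroot $\check\alpha:\mathbb C^*\to\tilde T$ is an embedding, so $\alpha(\tilde c)\approx1$. The kernel of $\alpha$ in $T$ is connected, because $G$ is adjoint. So we may take $x\in\ker\alpha$.

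By Lemma 7.1(1), relation (7.1) now holds for $I$ with a bounded complex cochain $x$. Then (7.2) gives $\delta\operatorname{Im}x\approx0$. Since $H^0(X,\underline{\mathfrak t})=0$, we get $\operatorname{Im}x\approx0$, and we may take $x$ real. ∎

### The linear estimate

Let $J$ be an approximate real structure. Put $\Psi(\dot a)=t\sum\dot a_ie_i\,dz$, so that $\nabla_{a+\dot a}=\nabla-\Psi(\dot a)$. For $\xi\in\Omega^0(\mathrm{ad}E_a)$ and $\dot a,\dot b\in\mathcal B$, define
$$L(\xi,\dot a,\dot b)=\nabla\xi+\Psi(\dot a)-J\,\overline{\Psi(\dot b)}.$$

**Proposition 7.3.** *In $L^2$ norms, $\|\xi\|+|\dot a|+|\dot b|\le e^{o(t)}\|L(\xi,\dot a,\dot b)\|$.*

*Proof.* Otherwise, along a subsequence, the minimum $\varepsilon$ of $\|L\|$ on the unit sphere is negligible. By Rellich's lemma there is a minimizer, and it satisfies $\nabla^*L=\varepsilon^2\xi$. By elliptic regularity, all derivatives of $\xi$ are moderate. Interpolation then gives $L(\xi,\dot a,\dot b)\approx0$ uniformly.

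Put $\beta_i(\dot a)=(\partial_{\dot a}Y_i)Y_i^{-1}$. Differentiating (2.1) gives $\nabla\beta_i(\dot a)=\Psi(\dot a)$. By the WKB form and Cauchy's estimates, $\beta_i=O(t)$ on $U_i^\circ$. Differentiating (6.1) gives
$$\beta_i(\dot a)-\beta_j(\dot a)\approx\iota(\partial_{\dot a}\kappa_{ij}).$$

The sections
$$\xi_i=\xi+\beta_i(\dot a)-J\,\overline{\beta_i(\dot b)}$$
are moderate on $U_i^\circ$ and satisfy $\nabla\xi_i\approx0$. By Lemma 7.1(3), $\xi_i\approx\iota(y_i)$ for some $y\in C^0(\underline{\mathfrak t})$. Since $J\,\overline{\iota(x)}\approx\iota(\bar x)$ for moderate $x$, we obtain
$$\delta y\approx\partial_{\dot a}\kappa-\overline{\partial_{\dot b}\kappa}.$$
Applying $\mathrm{pr}$, extended complex-linearly, gives
$$t\Big(\partial_{\dot a}[\lambda_a]-\overline{\partial_{\dot b}[\lambda_a]}\Big)+O(|\dot a|+|\dot b|)\approx0.$$

By Lemma 5.1(2), $\dot a\approx0$ and $\dot b\approx0$. Then $\delta y\approx0$, so $y\approx0$. Thus $\xi\approx0$ on compact sets outside the cores. Since also $\nabla\xi\approx0$, Lemma 7.1(1) gives $\xi\approx0$ everywhere. This contradicts the normalization. ∎

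### Correction to an exact real structure

**Proposition 7.4.** *Let $J$ be an approximate real structure. There is a unique negligible triple $(\xi,\dot a,\dot b)$, with $\xi$ measured in the Sobolev space $W^{3,2}$, such that*
$$I=e^{-\xi}J:\bar E_{a+\dot b}\to E_{a+\dot a}$$
*is flat. Moreover $\dot a=\dot b$, and the monodromy of $E_{a+\dot a}$ is conjugate into $G(\mathbb R)$.*

*Proof.* Introduce an additional unknown $\omega\in\Omega^2(\mathrm{ad}E_a)$ of class $W^{3,2}$. Consider the map
$$\mathcal F(\xi,\dot a,\dot b,\omega)=J\cdot\bar\nabla_{a+\dot b}-e^\xi\cdot\nabla_{a+\dot a}+\nabla^*\omega,$$
with values in $W^{2,2}$ one-forms. Then $\mathcal F(0)\approx0$, and the second derivative of $\mathcal F$ is moderate on the unit ball. The derivative at $0$ is $L+\nabla^*$. It is Fredholm of complex index $(2-2g)\dim G+2d=0$.

We claim that this derivative has a moderate inverse. The Killing form and the Hodge star identify $\nabla^*$ on two-forms with $\nabla$ on sections, up to uniformly equivalent norms. So Proposition 7.3 gives
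$$\|\omega\|\le e^{o(t)}\|\nabla^*\omega\|.\tag{7.3}$$
Also $\nabla L(\xi,\dot a,\dot b)=-(\nabla J)\wedge\overline{\Psi(\dot b)}$. Hence the inner product of $L(\xi,\dot a,\dot b)$ with $\nabla^*\omega$ is $O(e^{-ct}|\dot b|\,\|\omega\|)$. Combining these facts with Proposition 7.3 bounds $L+\nabla^*$ below by $e^{-o(t)}$ in $L^2$. Elliptic estimates, whose constants are polynomial in $t$, prove the claim.

The contraction mapping theorem now gives a negligible zero of $\mathcal F$. It is the only zero in a ball of radius $e^{-o(t)}$.

At this zero, $\eta=\nabla^*\omega$ is the difference of two flat connections. So $\eta$ is closed for their average, which differs negligibly from $\nabla$. By (7.3),
$$\|\eta\|^2=(\nabla\eta,\omega)\le e^{-ct}\|\eta\|\,\|\omega\|\le e^{-ct+o(t)}\|\eta\|^2.$$
Thus $\eta=0$ and $\omega=0$. This proves existence and uniqueness.

The map $\bar I^{-1}:\bar E_{a+\dot a}\to E_{a+\dot b}$ is also flat and negligibly close to $J$. By uniqueness, $\dot a=\dot b$ and $\bar I^{-1}=I$.

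At a point outside the cores, $I\approx He^{\sigma-\bar\sigma-2\pi ix}\bar H^{-1}$, and the exponent lies in $i\mathfrak t_{\mathbb R}$. So $I\approx Z\bar Z^{-1}$ for some bounded $Z\in G$. Write $Z^{-1}I\bar Z=e^{2y}$ with $y$ small. The relation $\bar I^{-1}=I$ gives $\bar y=-y$.

Let $Y$ be the solution for $E_{a+\dot a}$ with value $Ze^y$ at this point. Then $I=Y\bar Y^{-1}$ there, and hence on the whole universal cover. Since $I$ is single-valued, the monodromy of $Y$ satisfies $\rho=\bar\rho$. ∎

*Proof of Theorem B.* If the theorem failed on $\mathcal K$, it would fail along a sequence with $t_j\to\infty$, $c=1/j$ and $a_j$ convergent. So it suffices to prove its assertions along sequences, with negligible errors.

If $\Theta_t(a)\in\mathbf L$, then an approximate real structure exists, and Proposition 7.4 gives (2). If $t\cdot a$ is real, then Proposition 7.2 gives $\operatorname{dist}(\Theta_t(a),\mathbf L)\approx0$.

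Finally, suppose the real opers $t\cdot a$ and $t\cdot a'$ give the same lattice point. Let $I,I'$ be their flat isomorphisms. For small $\mathcal U$ the maps $\Theta_t/t$ are uniformly bi-Lipschitz, so $a\approx a'$. By Proposition 7.2 and (7.2), the associated cochains satisfy
$$\delta(x-x')\approx0\pmod{C^1(\underline\Lambda)}.$$
By Lemma 5.1(3), $\delta$ embeds the compact torus $C^0(\underline{\mathfrak t}_{\mathbb R})/C^0(\underline\Lambda)$ in $C^1(\underline{\mathfrak t}_{\mathbb R})/C^1(\underline\Lambda)$. Hence $x\approx x'$ modulo $C^0(\underline\Lambda)$, and $I\approx I'$ outside the cores.

The map $I'$ is moderate and $a\approx a'$, so $\nabla(I-I')\approx0$. Lemma 7.1(1) gives $I\approx I'$ everywhere. Uniqueness in Proposition 7.4, with $J=I$, forces $a=a'$. ∎

## 8. Proof of Theorem A

Put
$$\mathsf m_t=t^{-2d}\sum_{t\cdot a\ \rm real}\delta_a.$$
On each $\mathcal U$, the maps $\Theta_t/t$ converge in $C^1$ to the embedding $\Pi$. So the counting measures of the sets $\Theta_t^{-1}(\mathbf L)$, divided by $t^{2d}$, converge to $\mathrm{vol}$. By Theorem B and a partition of unity, $\mathsf m_t\to\mathrm{vol}$ against continuous functions with compact support in $\mathcal B^{\rm reg}$. By Theorem B(2), the same is true if we keep only opers with monodromy conjugate into $G(\mathbb R)$. Theorem C(1) now shows that $\mathrm{vol}$ is finite on bounded sets.

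Since $\lambda_{s\cdot a}=s\lambda_a$, we have $\mathrm{vol}(s\cdot\Omega)=s^{2d}\mathrm{vol}(\Omega)$ for $s>0$. So we may assume $\overline\Omega\subset\{\langle a\rangle<1\}$. Apply Proposition 4.2 to a nonzero polynomial vanishing on $\mathcal B\setminus\mathcal B^{\rm reg}$. It shows that no mass accumulates on that set. Thus $\mathsf m_t\to\mathrm{vol}$ on all of $\{\langle a\rangle<1\}$, and likewise for the restricted count. As $\mathrm{vol}$ is absolutely continuous, $\mathrm{vol}(\partial\Omega)=0$. Both counting formulas follow.

Finally, suppose a polynomial vanishes on all real opers. Its leading weighted-homogeneous part then vanishes on the support of $\mathrm{vol}$, which is all of $\mathcal B$. So the polynomial is zero. ∎
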